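\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem*{propintro}{Proposition}

\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{question}[thm]{Question}

\swapnumbers
\theoremstyle{definition}
\newtheorem{setup}[thm]{Notation and hypotheses}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\para}{\medskip\refstepcounter{thm}\noindent\textbf{\thethm. }}

\begin{document}

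\title[Uniruled varieties and complete intersections]{Uniruled varieties homeomorphic\\ to complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $Y$ be a complex projective manifold and let $X$ be a projective manifold homeomorphic to $Y$.

The topology does not in general determine the family to which $X$ belongs. For instance, there are diffeomorphic complete intersections of different multidegrees, which lie on different irreducible components of the moduli space (see \cite{LW82}).

More is known when $Y$ is a Fano manifold of very small degree.

If $Y$ is a projective space, then $X$ is isomorphic to $Y$ (see \cite{HK57} and \cite{Ya77}). The same holds if $Y$ is a quadric of dimension at least $3$ and $X$ is uniruled (see \cite{Br64}). In both cases the Pontryagin classes and the Riemann--Roch formula determine the index and the Hilbert function of $X$, and the degree is small enough for these to determine $X$.

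If $Y$ is a Fano manifold of dimension $n$, Picard number one and index $n-1$ or $n-2$, one can appeal to the classifications of Fujita and Mukai (see \cite{Fu90}, \cite{Mu89}, \cite{Me99} and \cite{OP17}). Ottem and Schreieder have given a numerical characterization of quintic hypersurfaces of dimension at least $3$ (see \cite{OS20}).

In higher degree, even the smooth limits of deformations of $Y$ are hard to describe. Mori constructed smooth limits of hypersurfaces of composite degree which are weighted complete intersections but not hypersurfaces. He asked whether, in dimension at least $3$, a smooth limit of hypersurfaces of prime degree is a hypersurface (see \cite{Mo75} and \cite{OS20}). For hypersurfaces the main difficulty is that the ample generator of the Picard group might have base points. In higher codimension there is a second one. Even if $X$ were embedded with the numerical invariants of a complete intersection, it would remain to find its equations. This is a problem of the same nature as Hartshorne's conjecture (see \cite{Ha74} and, for manifolds defined by quadrics, \cite{IR13}).

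\medskip

We determine all uniruled manifolds homeomorphic to a complete intersection $Y$, of any codimension and any multidegree, when the index of $Y$ is at least $\frac{4}{5}\dim Y+1$. The starting point is Druel's computation of Chern classes on the family of minimal rational curves through a point (see \cite{Dr06}). We use it to show that the top Chern class of an obstruction bundle is nonzero, and this produces the equations of $X$ one degree at a time.

\section{Statement of the results}

Fix $\bd=(d_1,\dots,d_q)$ with $q\ge 1$ and all $d_j\ge 2$, and put
$$c:=\sum_{j=1}^q(d_j-1).$$
Let $n>2c$, put $N:=n+q$, and let $Y\subset\PP^N$ be a smooth complete intersection of multidegree $\bd$. It is a Fano manifold of dimension $n$ and index $n+1-c$.

A \textit{weighted complete intersection of type $\bd$} is a subscheme
$$X\subset\PP(1^{N+1},w_1,\dots,w_\rho),\qquad \rho\ge 0,\quad w_a\ge 2,$$
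defined by $q+\rho$ equations of degrees $d_1,\dots,d_q,w_1,\dots,w_\rho$, with the following two properties. The differentials of the equations are independent at every point of $X$, and the coordinates of weight one have no common zero on $X$. Such a scheme is smooth of dimension $n$. For $\rho=0$ it is an ordinary complete intersection.

\begin{setup}\label{setup}
Let $X$ be a connected complex projective manifold of dimension $n>2c$, let $L=\cO(1)$ be an ample line bundle on $X$, and let $h:=c_1(L)$. Assume that
\begin{enumerate}
\item[(a)] $c_1(X)=(n+1-c)h$;
\item[(b)] the total Pontryagin class of $X$ in $H^*(X,\QQ)$ is
$$(1+h^2)^{N+1}\prod_{j=1}^q(1+d_j^2h^2)^{-1};$$
\item[(c)] $H^{2k}(X,\ZZ)=\ZZ h^k$ for $2k<n$.
\end{enumerate}
No assumption is made on the linear system $|L|$.
\end{setup}

The main results are as follows.

\begin{thmintro}[see Theorem \ref{main}]
Assume $n\ge 5c$. A uniruled projective manifold is homeomorphic to $Y$ if and only if it is isomorphic to a weighted complete intersection of type $\bd$. All these manifolds are deformation equivalent to $Y$.
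\end{thmintro}

\begin{thmintro}[see Theorem \ref{ring}]
Under the hypotheses \ref{setup}, if $n\ge 5c$, then the ring $\bigoplus_{k\ge 0}H^0(X,\cO(k))$ is a complete intersection, and $X$ is a weighted complete intersection of type $\bd$.
\end{thmintro}

In this range the analogue of Mori's question has a positive answer in every codimension.

\begin{corintro}[see Corollary \ref{prime}]
Assume that $n\ge 5c$ and that $d_1,\dots,d_q$ are prime. Then every uniruled projective manifold homeomorphic to $Y$ is a complete intersection of multidegree $\bd$ in $\PP^N$. So is every fibre of a smooth projective family over a connected base which has $Y$ as a fibre.
\end{corintro}

Part of the argument needs only $n>2c$.

\begin{propintro}[see Propositions \ref{free} and \ref{quadrics}]
Under the hypotheses \ref{setup}, the linear system $|L|$ has no base point. If all the $d_j$ equal $2$, then $X$ is a complete intersection of $q$ quadrics.
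\end{propintro}

\begin{rems}
Weights cannot be avoided if some $d_j$ is composite, as Mori's construction shows. Let $d_1=kw$ with $k,w\ge 2$, and let $f_1,\dots,f_q,g$ be general forms of degrees $d_1,\dots,d_q,w$ in $N+1$ variables. The equations
$$y^k=f_1,\qquad f_2=\dots=f_q=g=0$$
define a weighted complete intersection of type $\bd$ in $\PP(1^{N+1},w)$ on which $L$ is not very ample.

The constant $5$ comes from a dimension count in the proof of Proposition \ref{extension}. We do not claim that it is optimal.
\end{rems}

\begin{question}
Does the first theorem hold as soon as $n>2c$?
\end{question}

\section{Base points of the linear system $|L|$}

The hypotheses \ref{setup} are in force until the end of the proof of Theorem \ref{ring}.

\para Let $R:=\bigoplus_{k\ge 0}H^0(X,\cO(k))$. The Todd class $e^{c_1/2}\hat A$ depends only on $c_1$ and the Pontryagin classes. The Hilbert polynomials of $(X,L)$ and $(Y,\cO_Y(1))$ are therefore proportional. Both varieties are Fano, so both polynomials take the value $1$ at $0$, and they are equal. By Kodaira vanishing, $H^j(X,\cO(k))=0$ for $0<j<n$ and all $k$, and also for $j=n$ and $k\ge 0$. Thus $R$ is a Cohen--Macaulay domain of dimension $n+1$, with Hilbert series
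\begin{equation}\label{hilbert}
\sum_{k\ge 0}\dim R_k\,t^k=\frac{\prod_j(1-t^{d_j})}{(1-t)^{N+1}}.
\end{equation}

\para A \textit{line} is a morphism $\PP^1\to X$ of $L$-degree one, up to reparametrization. A line cannot degenerate to a reducible or multiple curve. The lines are therefore parametrized by a projective scheme $V$, which we give its reduced structure. Let
\begin{equation*}
\begin{CD}
U @>{\iota}>> X \\
@V{\pi}VV\\
V
\end{CD}
\end{equation*}
be the universal $\PP^1$-bundle and its evaluation map. For $x\in X$, put $V_x:=\iota^{-1}(x)$ and $U_x:=V_x\times_VU$.

Through every point of $X$ passes a rational curve of anticanonical degree at most $n+1$ (see \cite{Mo79}, or \cite{De01} Theorem 3.4). It is a line because $2(n+1-c)>n+1$. So $V_x$ is nonempty for every $x$. Each of its irreducible components has dimension at least $n-c-1$ (see \cite{Ko96} II.1.7). By bend and break, the map $U_x\to X$ is finite over $X\setminus\{x\}$ (see \cite{De01} Proposition 3.2). Hence the lines through $x$ sweep out a closed subset of dimension at least $n-c$.

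\begin{lem}\label{meet}
Let $x\in X$ and let $C\subset X$ be an irreducible closed subset of dimension at least $c$. The points of $C$ which lie on a line through $x$ form a nonempty closed set of dimension at least $\dim C-c$.
\end{lem}

\begin{proof}
The union of the lines through $x$ contains a subvariety of codimension $c$. By (c), its class is a positive multiple of $h^c$, so it meets $C$. The bound on the dimension holds because $X$ is smooth.
\end{proof}

The proof of the next lemma follows an argument of Kobayashi and Ochiai (see \cite{KO73}).

\begin{lem}\label{regular}
Any $c+1$ linearly independent elements of $R_1$ form a regular sequence in $R$.
\end{lem}

\begin{proof}
Call them $y_1,\dots,y_{c+1}$. Suppose that $y_1,\dots,y_{k-1}$ is a regular sequence which generates a prime ideal. The element $y_k$ is not in this ideal, so $y_1,\dots,y_k$ is regular. If $k\le c$, the subscheme of $X$ that it defines has class $h^k$. By (c), every irreducible component of this subscheme has class a positive integer multiple of $h^k$. The subscheme is therefore irreducible and generically reduced. As $R/(y_1,\dots,y_k)$ is Cohen--Macaulay, it is a domain, and the induction continues.
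\end{proof}

Let $P$ be the symmetric algebra of $R_1$. It has dimension $N+1>n+1$, so the map $P\to R$ is not injective.

\begin{lem}\label{strength}
Let $F\ne 0$ be a homogeneous element of smallest degree in the kernel of $P\to R$. Then $F$ lies in no ideal of $P$ generated by at most $c+1$ linear forms.
\end{lem}

\begin{proof}
Let $m=\deg F$. For $k<m$ the map $P_k\to R_k$ is injective, and it is bijective because $\dim R_k\le\dim P_k$ by \eqref{hilbert}. Suppose that $F=\sum_{a=1}^jy_ag_a$, where the $y_a$ are independent linear forms and $j\le c+1$. By Lemma \ref{regular}, there is a skew-symmetric matrix $(u_{ab})$ with entries in $R_{m-2}=P_{m-2}$ such that $g_a=\sum_bu_{ab}y_b$ in $R_{m-1}=P_{m-1}$. Then $F=\sum u_{ab}y_ay_b=0$ in $P$, a contradiction.
\end{proof}

\begin{prop}\label{free}
The linear system $|L|$ has no base point. It defines a finite morphism $\varphi:X\to\PP^N$.
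\end{prop}

\begin{proof}
Suppose that $b$ is a base point. Let $y_1,\dots,y_j$ be a basis of the space of sections of $L$ which vanish to order at least two at $b$. They vanish on every line through $b$, hence on a subset of codimension at most $c$. Lemma \ref{regular} gives $j\le c$.

Complete them to a basis of $R_1$ with sections $x_1,\dots,x_k$. These vanish at $b$ and have independent differentials there. Let $F(x,y)$ be as in Lemma \ref{strength}, of degree $m$. It vanishes on $X$, and the term of order $m$ of its Taylor expansion at $b$ is $F(dx,0)$. Thus $F(x,0)=0$, that is, $F\in(y_1,\dots,y_j)$. This contradicts Lemma \ref{strength}. The morphism $\varphi$ is finite because $L$ is ample.
\end{proof}

\begin{prop}\label{quadrics}
If all the $d_j$ equal $2$, then $\varphi$ embeds $X$ as a complete intersection of $q$ quadrics.
\end{prop}

\begin{proof}
Here $c=q$. By \eqref{hilbert}, there are $q$ independent quadrics containing $\varphi(X)$. Let $X'$ be their intersection. By Lemma \ref{strength}, each of their nonzero linear combinations has rank at least $2q+3$. The locus in $\PP^N$ where their differentials are dependent therefore has codimension at least $2q+3-(q-1)=q+4$. So $X'$ is a normal complete intersection of dimension $n$. It is integral, hence equal to $\varphi(X)$. Its homogeneous coordinate ring injects into $R$, and the two rings have the same Hilbert series.
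\end{proof}

\section{A computation of Chern classes}

From now on we assume $n\ge 5c$.

\para Let $\widehat X$ be the complement of the vertex in $\operatorname{Spec}R$. It is a principal $\CC^*$-bundle over $X$. Let $E$ be the vector bundle on $X$ such that the local sections of $E(k)$ are the $1$-forms on $\widehat X$ homogeneous of degree $k$. There is an exact sequence
$$0\longrightarrow\Omega^1_X\longrightarrow E\longrightarrow\cO_X\longrightarrow 0.$$

Let $X_0\subset X_1\subset X$ be the open sets on which the differential of $\varphi$ has rank $n$ and rank at least $n-1$ respectively. The restriction of $\varphi$ to any subvariety is finite, hence generically an immersion. So $X_0$ is nonempty and $X\setminus X_1$ has codimension at least two.

The morphism $\varphi$ maps every line isomorphically onto a line of $\PP^N$, so we may regard lines as smooth curves $\ell\subset X$. A line is \textit{good} if it meets $X_1$.

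\begin{lem}\label{h1}
Let $\ell$ be a good line and let $k\ge 0$. Then $h^1(\ell,E(k))\le c$. If $\ell$ meets $X_0$, then $h^1(\ell,E(k))=0$.
\end{lem}

\begin{proof}
By Proposition \ref{free}, the Cohen--Macaulay ring $R$ is a free module over the subring generated by $n+1$ general linear forms. By \eqref{hilbert}, it has a basis in degrees at most $c$. So $R$ is generated as an algebra in degrees at most $c$, and the differentials of the generators present $E$ as a quotient of a sum of line bundles $\cO(-w)$ with $w\le c$. Every summand of $E|_\ell$ thus has degree at least $-c$.

The cokernel of $R_1\otimes\cO(-1)\to E$ is $\Omega^1_{X/\PP^N}$. Its restriction to $\ell$ has generic rank at most one, and generic rank zero if $\ell$ meets $X_0$. This rank bounds the number of summands of $E|_\ell$ of degree at most $-2$. Both assertions follow.
\end{proof}

\para\label{cone} Let $x\in X$, let $T$ be a smooth projective variety and let $T\to V_x$ be a morphism. We again write $\pi:U_T\to T$ and $\iota:U_T\to X$ for the induced family of lines. It has a section $\sigma_0$ which is contracted to $x$. Suppose given a section $\sigma$ disjoint from $\sigma_0$, and put
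$$p:=\iota\circ\sigma:T\longrightarrow X,\qquad\lambda:=p^*h.$$
The line bundles $\iota^*L$ and $\cO(\sigma)$ have degree one on the fibres of $\pi$ and are trivial on $\sigma_0$, so they are isomorphic. The following lemma is the Grothendieck--Riemann--Roch computation of \cite{Dr06}, carried out in all degrees.

\begin{lem}\label{grr}
Let $\mathcal F$ be a virtual vector bundle on $U_T$. Suppose that $\ch(\mathcal F)=g(\iota^*h)$ in degrees at most $r+1$, where $g\in\QQ[[t]]$. Then $\ch(\pi_!\mathcal F)=\tilde g(\lambda)$ in degrees at most $r$, where
$$\tilde g(t):=g(0)+\frac{g(t)-g(0)}{1-e^{-t}}.$$
If $g=e^{-kt}$ with $k\ge 1$, then $\tilde g=-(e^{-t}+\dots+e^{-(k-1)t})$.
\end{lem}

\begin{proof}
The restriction of $T_\pi$ to $\sigma$ is the normal bundle of $\sigma$, and has first Chern class $\lambda$. For $k\ge 1$ we have $\iota^*h^k=\sigma\cdot\pi^*\lambda^{k-1}$, and so
$$\pi_*\big(\iota^*h^k\cdot\td(T_\pi)\big)=\frac{\lambda^k}{1-e^{-\lambda}}.$$
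Moreover $\pi_*\td(T_\pi)=\ch(\pi_!\cO)=1$. The Grothendieck--Riemann--Roch formula gives the result.
\end{proof}

The hypotheses \ref{setup} prescribe only $c_1(X)$ and the even part of the Chern character of $X$. The lines determine the odd part in low degrees.

\begin{prop}\label{chern}
In degrees at most $2c$ we have
$$\ch(E)=(N+1)e^{-h}-\sum_{j=1}^qe^{-d_jh}.$$
\end{prop}

\begin{proof}
Let $g'(t):=(N+1)e^{-t}-\sum_je^{-d_jt}$. Since $4c<n$, hypothesis (c) gives a polynomial $g$ such that $\ch(E)=g(h)$ in degrees at most $2c$. By (b), the series $g-g'$ is odd modulo $t^{2c+1}$.

Take $x\in X_0$, and let $T$ be a desingularization of an irreducible component of $V_x$. Let $\sigma$ be the inverse image in $U_T$ of a member of $|L|$ which does not contain $x$. The map $p$ is generically finite and $\dim T\ge n-c-1\ge 2c$, so $\lambda^{2c}\ne 0$. By Lemma \ref{h1}, the class $\pi_!\iota^*E$ is that of a vector bundle of rank $\chi(\ell,E)=c$. By Lemma \ref{grr}, its Chern classes are multiples of powers of $\lambda$. Write its total Chern class as $\prod_{k=1}^c(1-a_k\lambda)$ with $a_k\in\CC$. Then
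$$\tilde g\equiv\sum_{k=1}^ce^{-a_kt}\pmod{t^{2c}}\qquad\text{and}\qquad\tilde g'=\sum_{k=1}^ce^{-a'_kt},$$
where the $a'_k$ are the integers $1,\dots,d_j-1$ for $1\le j\le q$.

Put $b_k:=a_k+\frac12$ and $b'_k:=a'_k+\frac12$. We have $g-g'=(1-e^{-t})(\tilde g-\tilde g')$, and the even part of $(1-e^{-t})e^{-a_kt}$ is $-2\sinh(t/2)\sinh(b_kt)$. Hence $\sum_kb_k^j=\sum_k(b'_k)^j$ for all odd $j\le 2c-1$. Taking logarithms, we see that the polynomials
$$\prod_k(1+b_kt)(1-b'_kt)\qquad\text{and}\qquad\prod_k(1-b_kt)(1+b'_kt)$$
agree modulo $t^{2c+1}$. They have degree at most $2c$, so they are equal. The $b'_k$ are positive, so $\prod(1+b'_kt)$ is prime to $\prod(1-b'_kt)$, and it must equal $\prod(1+b_kt)$. Thus the $a_k$ are the $a'_k$ up to order, and $g\equiv g'$ modulo $t^{2c+1}$.
\end{proof}

\section{Extension of sections given on a line}

\para Let $X^\circ\subset X$ be an open set which contains every good line. It contains $X_1$. By Lemma \ref{meet}, its complement has dimension less than $c$, hence codimension at least three. Let $\alpha:A\to B$ be a morphism of vector bundles on $X^\circ$, not necessarily of constant rank. A \textit{null section} is a section of $A|_\ell$ killed by $\alpha$, where $\ell$ is a good line.

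The idea of propagating an extremal subbundle from line to line goes back to Barth and Van de Ven (see \cite{BV74}). Here the propagation is forced by a top Chern class, and no bound on the ranks of $A$ and $B$ is needed.

\begin{prop}\label{extension}
Assume the following.
\begin{enumerate}
\item For every good line $\ell$, the group $H^1(\ell,A(-1))$ is zero and the map $H^0(\ell,A(-1))\to H^0(\ell,B(-1))$ is injective.
\item For every good line $\ell$ we have $h^1(\ell,B(-1))\le c$, and $h^1(\ell,B(-1))=0$ if $\ell$ meets $X_0$.
\item In degrees at most $c+1$ we have $\ch(B)-\ch(A)=k-\sum_je^{-a_jh}$, where $k$ is an integer and the $a_j$ are positive integers whose sum $r$ satisfies $0\le r\le c$.
\end{enumerate}
Then every null section is the restriction of an element of $H^0(X^\circ,\ker\alpha)$.
\end{prop}

\begin{proof}
By (1), a nonzero null section vanishes nowhere. In particular, two null sections on the same line which agree at one point are equal. By (3),
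$$\chi(\ell,B(-1))-\chi(\ell,A(-1))=r.$$

Let $V'\subset V$ be the open set of good lines, let $U':=\pi^{-1}(V')$, and let $\bA$ be the total space of $A$. The spaces $H^0(\ell,A)$ form a vector bundle on $V'$, in which the null sections form a closed cone $\Phi$. Evaluation of sections gives a morphism $\ev:\Phi\times_{V'}U'\to\bA$. The induced morphism
\begin{equation}\label{finite}
\Phi\times_{V'}U'\longrightarrow\bA\times_XU'
\end{equation}
is finite. Indeed, it is the restriction of a morphism of vector bundles over $U'$ to a closed cone which meets the kernel only along the zero section.

Let $s_0$ be a null section on $\ell_0$. Choose $z\in\ell_0\cap X_1$ and put $v:=s_0(z)$.

\medskip

\textit{Step 1. The null sections through $v$ sweep out a large subvariety.} Let $Z:=\ev^{-1}(v)$. All lines through $z$ are good, so by \eqref{finite} the set $Z$ is finite over $V_z$. In particular it is complete.

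The sections of $A$ on lines through $z$ which take the value $v$ at $z$ form an affine bundle over $V_z$, of rank $h^0(\ell_0,A(-1))$. For such a section $s$, the section $\alpha(s)$ vanishes at $z$. Near $\ell_0$, the cohomology of $\iota^*B(-\sigma_0)$ along the fibres of $U_x\to V_x$, for $x=z$, is computed after any base change by a map of free modules $K^0\to K^1$ (see \cite{Mum70} \S5). We may take this map to be zero at $\ell_0$, so that $K^0$ has rank $h^0(\ell_0,B(-1))$. The condition $\alpha(s)=0$ is then given near $s_0$ by that many equations. Hence
$$\dim Z\ge n-c-1+h^0(\ell_0,A(-1))-h^0(\ell_0,B(-1))\ge n-2c-r-1.$$

The graphs of the sections parametrized by $Z$ cover a complete subset of $\bA$. By bend and break, its dimension is at least $n-2c-r$. Since $n\ge 5c\ge 3c+2r$, it contains an irreducible complete subvariety $C$ of dimension $c+r$. The projection $C\to X$ is proper and affine, so it is finite.

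\medskip

Let $\Phi_C\subset\Phi$ be the set of null sections whose graph meets $C$. It is the image of $\ev^{-1}(C)$, which is finite over $C\times_XU'$ by \eqref{finite}. So $\Phi_C$ is closed in $\Phi$ and proper over $V'$. It follows that $\Phi_C\times_{V'}\iota^{-1}(X_1)$ is proper over $X_1$. Its image under $\ev$ is therefore a closed subset
$$\Gamma\subset\bA|_{X_1}$$
which is finite over $X_1$. All its points are killed by $\alpha$.

\medskip

\textit{Step 2. The set $\Gamma$ dominates $X$.} Let $x\in X_0$ be a point outside the image of $C$. By Lemma \ref{meet}, there are a smooth projective variety $T$ of dimension $r$ and a morphism $T\to C\times_XU_x$ such that the induced map $p:T\to X$ is generically finite onto its image. We obtain a family of lines $\pi:U_T\to T$ through $x$, with a section $\sigma$ such that $\iota\circ\sigma=p$. Since $x\notin p(T)$, we are in the situation of \ref{cone}, and $\lambda^r>0$. The map $T\to C$ is a section $u$ of $p^*A$ killed by $\alpha$.

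By (1) and (2), the sheaves $\pi_*\iota^*A(-\sigma)$ and $\pi_*\iota^*B(-\sigma)$ are vector bundles whose formation commutes with base change, and $\alpha$ embeds the first as a subbundle of the second. Let $G$ be the quotient. It has rank $r$.

Locally on $T$, lift $u$ to a section $\tilde u$ of $\pi_*\iota^*A$. Then $\alpha(\tilde u)$ vanishes along $\sigma$, and its class in $G$ does not depend on the lift. This defines a global section of $G$. It vanishes at $t\in T$ if and only if $u(t)$ is a value of a null section on the line $\ell_t$.

Now $\cO(-\sigma)=\iota^*L^{-1}$. By (3) and Lemma \ref{grr}, we have $\ch(G)=\sum_j(e^{-\lambda}+\dots+e^{-a_j\lambda})$, and so
$$c_r(G)=(-1)^r\Big(\prod_ja_j!\Big)\lambda^r\ne 0.$$
Every section of $G$ therefore has a zero. (If $r=0$, then $T$ is a point and $G=0$.) So some null section on a line through $x$ has a graph which meets $C$, and $\Gamma$ has a point over $x$.

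\medskip

\textit{Step 3. A dominant component of $\Gamma$ is a graph.} Let $\Gamma_0$ be an irreducible component of $\Gamma$ which dominates $X_1$, and let $\widetilde\Gamma_0$ be its normalization. Suppose that $\widetilde\Gamma_0\to X_1$ is branched along a divisor $D$.

Let $\ell$ be a general member of a covering family of lines. It is free, so it avoids any given subset of codimension two, and the evaluation map of the family is smooth along it (see \cite{Ko96} II.3.7 and II.3.5.4). Thus $\ell\subset X_1$, and by generic smoothness $\ell$ is transverse to $D$. It meets $D$ because the closure of $D$ is ample, and it does so at general points of $D$. Some component of the inverse image of $\ell$ in $\widetilde\Gamma_0$ is therefore ramified over $\ell$. Let $\ell'$ be its normalization and let $f:\ell'\to\ell$ be the projection. Then $\deg f>1$, and $\ell'\to\Gamma_0$ is birational onto its image because $\ell$ is general.

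The map $\ell'\to\Gamma_0\subset\bA$ is a section of $f^*K$, where $K:=\ker(A|_\ell\to B|_\ell)$. By (1), the bundle $K$ is a sum of line bundles of degrees at most $0$. So $H^0(\ell',f^*K)=H^0(\ell,K)$, and $\ell'\to\Gamma_0$ factors through $f$. This is a contradiction.

By purity of the branch locus, $\widetilde\Gamma_0\to X_1$ is \'etale. The Fano manifold $X$ is simply connected (see \cite{De01} Chapters 4 and 5), and so is $X_1$. Hence $\Gamma_0$ is the graph of a section $s$ of $A$ over $X_1$, killed by $\alpha$. Since $X\setminus X_1$ has codimension at least two, $s$ extends to $X^\circ$.

\medskip

\textit{Step 4. The section $s$ extends $s_0$.} Choose a point of $\Gamma_0$. It lies on the graph of a null section $s_1$, on a line $\ell_1$, and this graph meets $C$. It therefore meets the graph of a null section $s_2$, on a line $\ell_2$ through $z$, with $s_2(z)=v$. The restriction of $s$ to any good line is a null section. We get in turn $s|_{\ell_1}=s_1$, $s|_{\ell_2}=s_2$, $s(z)=v$ and $s|_{\ell_0}=s_0$.
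\end{proof}

\section{Proof of the results}

\para Choose a minimal system of homogeneous generators $z_a$ of the algebra $R$, of degrees $w_a$. Write $R=S/I$, where $S$ is the graded polynomial ring in the $z_a$, and let $\mathfrak m\subset S$ be the ideal generated by the variables. Then $I\subset\mathfrak m^2$. Choose a minimal system of homogeneous generators $F_b$ of $I$, of degrees $m_b$. For $m\ge 0$, put
$$W_m:=\bigoplus_{w_a\le m}\cO(-w_a)\,dz_a,\qquad M_m:=\bigoplus_{m_b\le m}\cO(-m_b).$$
The differentials $dF_b$ and the restriction of forms to $\widehat X$ give a complex
$$M_m\longrightarrow W_m\longrightarrow E.$$

\begin{lem}\label{count}
Let $m\ge 1$. If $M_m\to W_m$ is generically injective, then
$$\sum_{w_a\le m}t^{w_a}-\sum_{m_b\le m}t^{m_b}=(N+1)t-\sum_{d_j\le m}t^{d_j}.$$
\end{lem}

\begin{proof}
Introduce a variable $T_b$ of degree $m_b$ for each $b$ with $m_b\le m$, and consider the graded homomorphism
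$$R[T_b]\longrightarrow\bigoplus_{k\ge 0}I^k/I^{k+1},\qquad T_b\longmapsto F_b\in I/I^2.$$
It is surjective in degrees at most $m$. By hypothesis, these $F_b$ are part of a regular system of parameters of the local ring $S_I$. So the homomorphism becomes injective after tensoring with the fraction field of $R$, and it is therefore injective. Its target has the same Hilbert series as $S$. By \eqref{hilbert},
$$\frac{\prod_j(1-t^{d_j})}{(1-t)^{N+1}}\equiv\frac{\prod_{m_b\le m}(1-t^{m_b})}{\prod_{w_a\le m}(1-t^{w_a})}\pmod{t^{m+1}}.$$
It remains to compare the exponents of $1-t^k$ for $k=1,\dots,m$ in turn.
\end{proof}

\begin{prop}\label{induction}
For every $m\ge 0$ and every good line $\ell$,
\begin{enumerate}
\item[(i)] the map $M_m\to W_m$ is injective on the fibre at each point of $\ell$;
\item[(ii)] the sequence $H^0(\ell,M_m(m))\to H^0(\ell,W_m(m))\to H^0(\ell,E(m))$ is exact.
\end{enumerate}
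\end{prop}

\begin{proof}
For $m=0$ we have $M_0=W_0=0$. Let $m\ge 1$ and assume the result for $m-1$. Let $X^\circ$ be the open set on which $M_{m-1}\to W_m$ is injective on fibres. It contains every good line. On $X^\circ$, consider the natural map
$$\alpha:A:=(W_m/M_{m-1})(m)\longrightarrow B:=E(m).$$

We check the hypotheses of Proposition \ref{extension}. The bundle $A$ is globally generated, so $H^1(\ell,A(-1))=0$. Since $H^1(\ell,M_{m-1}(m-1))=0$, we have
$$H^0(\ell,A(-1))=H^0(\ell,W_{m-1}(m-1))/H^0(\ell,M_{m-1}(m-1)),$$
and this space injects into $H^0(\ell,B(-1))$ by induction. This proves (1). Hypothesis (2) is Lemma \ref{h1}. Finally, Proposition \ref{chern}, together with Lemma \ref{count} for $m-1$ if $m\ge 2$, gives
$$\ch(B)-\ch(A)=k-\sum_{d_j>m}e^{-(d_j-m)h}$$
in degrees at most $2c$, for some integer $k$. Here the generators of degree exactly $m$ contribute only to $k$. As $\sum_{d_j>m}(d_j-m)\le c$, hypothesis (3) holds.

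Let $J\subset I_m$ be the span of the $F_b$ of degree $m$. Each $F\in J$ defines a section $dF$ of $\ker\alpha$. We prove two claims.

\medskip

\textit{Every section of $\ker\alpha$ over $X^\circ$ is of the form $dF$ with $F\in J$.} The complement of $X^\circ$ has codimension at least three, so $H^0(X^\circ,\cO(j))=R_j$ and $H^1(X^\circ,\cO(j))=0$ for all $j$. A section of $\ker\alpha$ is therefore represented by a polynomial $1$-form $\nu=\sum g_a\,dz_a$, homogeneous of degree $m$, whose pullback to $\widehat X$ is zero. Let $\xi:=\sum w_az_a\,\partial/\partial z_a$ be the Euler field. Cartan's formula reads
$$m\nu=d(i_\xi\nu)+i_\xi\,d\nu.$$
Since $\xi$ is tangent to $\widehat X$, the polynomial $i_\xi\nu$ lies in $I_m$. The image of its differential in $A$ is thus $dF$ for some $F\in J$.

It remains to see that $i_\xi\,d\nu$ has image zero in $A$. A good line $\ell$ lifts to an equivariant map $f:\CC^2\setminus\{0\}\to\widehat X$. Let $t_0,t_1$ be coordinates on $\CC^2$. Contracting $d\nu$ with $\partial f/\partial t_0$ and $\partial f/\partial t_1$ gives two sections $\nu_0,\nu_1$ of $W_m(m-1)|_\ell$. Their images in $E(m-1)|_\ell$ are zero, because these vectors are tangent to $\widehat X$ and the pullback of $d\nu$ to $\widehat X$ is zero. By (1), their images in $A(-1)|_\ell$ are zero. Along $\ell$ we have $i_\xi\,d\nu=t_0\nu_0+t_1\nu_1$. The good lines cover $X_1$, and the claim follows.

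\medskip

\textit{If $F\in J$ and the section $dF$ of $A$ vanishes at a point of a good line, then $F=0$.} A null section with a zero is zero. So $dF$ vanishes on the whole line, hence at a point $z\in X_1$, hence on all lines through $z$. These sweep out a set of dimension at least $n-c\ge c$. By Lemma \ref{meet}, every point of $X_1$ lies on a line which meets this set. So $dF$ vanishes on $X_1$, and therefore on $X^\circ$. This means that there are $g_b\in S_{m-m_b}$, for $m_b<m$, such that all the coefficients of the form $dF-\sum g_b\,dF_b$ lie in $I$. Contracting with $\xi$ gives
$$mF-\sum m_bg_bF_b\in\mathfrak mI.$$
Hence $F\in\mathfrak mI$, and $F=0$ by minimality of the system $(F_b)$.

\medskip

The second claim says that $J\otimes\cO\to A$ is injective on the fibre at each point of a good line, which gives (i). The first claim and Proposition \ref{extension} show that every null section is the restriction of some $dF$ with $F\in J$, which gives (ii).
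\end{proof}

\begin{thm}\label{ring}
Under the hypotheses \ref{setup}, if $n\ge 5c$, then $R$ is a complete intersection, and $X$ is a weighted complete intersection of type $\bd$.
\end{thm}

\begin{proof}
By Proposition \ref{induction}, Lemma \ref{count} applies for every $m$. For large $m$ it gives
$$\sum_at^{w_a}-\sum_bt^{m_b}=(N+1)t-\sum_jt^{d_j}.$$
All the $m_b$ are at least $2$. So there are $N+1$ generators of degree one, and if the other generators have degrees $w_1,\dots,w_\rho$, then the $F_b$ have degrees $d_1,\dots,d_q,w_1,\dots,w_\rho$. Their number $q+\rho$ is the height of $I$, so $R$ is a complete intersection. Their differentials are independent along $\widehat X$ because $\widehat X$ is smooth. The generators of degree one have no common zero by Proposition \ref{free}.
\end{proof}

We now drop the standing hypotheses \ref{setup}. The next lemma is the argument of Hirzebruch and Kodaira (see \cite{HK57} and \cite{OP17} \S4).

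\begin{lem}\label{topology}
A uniruled projective manifold $X$ homeomorphic to $Y$ satisfies the hypotheses \ref{setup}.
\end{lem}

\begin{proof}
Since $X$ is uniruled and $b_2(X)=1$, it is a Fano manifold with $\operatorname{Pic}(X)=H^2(X,\ZZ)\simeq\ZZ$. Let $L$ be the ample generator. The homeomorphism identifies $h$ with the hyperplane class of $Y$, up to sign. The Lefschetz hyperplane theorem gives (c), and the topological invariance of rational Pontryagin classes gives (b) (see \cite{No65}). The positive integers $L^n$ and $\deg Y$ agree up to sign, so they are equal.

Let $i:=n+1-c$ and write $c_1(X)=i'h$ with $i'>0$. The second Stiefel--Whitney class is a topological invariant, so $i'=i+2u$ with $u\in\ZZ$ and $u>-i/2$. The Riemann--Roch formula gives
$$1=\chi(X,\cO_X)=\chi(Y,\cO_Y(u)).$$
The right-hand side is zero for $-i<u<0$ and greater than $1$ for $u>0$. Hence $u=0$, which is (a).
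\end{proof}

\begin{thm}\label{main}
Assume $n\ge 5c$. A uniruled projective manifold is homeomorphic to $Y$ if and only if it is isomorphic to a weighted complete intersection of type $\bd$. All these manifolds are deformation equivalent to $Y$.
\end{thm}

\begin{proof}
The condition is necessary by Lemma \ref{topology} and Theorem \ref{ring}.

Conversely, let $X$ be a weighted complete intersection of type $\bd$. Call the coordinates $x_0,\dots,x_N,y_1,\dots,y_\rho$ and the equations $F_1,\dots,F_q,G_1,\dots,G_\rho$, where $\deg F_j=d_j$ and $\deg G_a=\deg y_a=w_a$. As in Mori's examples, consider the projective family
$$X_t:\qquad F_1=\dots=F_q=0,\qquad G_a=ty_a\quad(1\le a\le\rho).$$
The two conditions in the definition of a weighted complete intersection of type $\bd$ are open, so the family is smooth near $t=0$. For all but finitely many $t$, the $x_k$ and the $G_a-ty_a$ form a system of homogeneous coordinates. For small $t\ne 0$, the variety $X_t$ is thus a smooth complete intersection of multidegree $\bd$ in $\PP^N$. These form a connected family. So $X$ is deformation equivalent to $Y$, and in particular diffeomorphic to it.
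\end{proof}

\begin{cor}\label{prime}
Assume that $n\ge 5c$ and that $d_1,\dots,d_q$ are prime. Then every uniruled projective manifold homeomorphic to $Y$ is a complete intersection of multidegree $\bd$ in $\PP^N$. So is every fibre of a smooth projective family over a connected base which has $Y$ as a fibre.
\end{cor}

\begin{proof}
Take the minimal presentation of $R$ found in the proof of Theorem \ref{ring}, and suppose that $\rho\ge 1$. Let $y$ be a generator of largest degree $w\ge 2$. The point at which only $y$ is nonzero is not on $X$, because $|L|$ has no base point. So one of the $F_b$ contains a monomial $y^k$, and $k\ge 2$ since $I\subset\mathfrak m^2$. Its degree $kw$ is larger than every $w_a$, so it is one of the $d_j$. This is impossible because $kw$ is not prime. Hence $\rho=0$.

In a family as in the statement, every fibre is diffeomorphic to $Y$. The first Chern class of $Y$ is a positive multiple of the class of a relatively ample line bundle, so the same holds on every fibre. The fibres are therefore Fano, hence uniruled, and the first assertion applies.
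\end{proof}

\end{document}
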